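# Tiling the Plane with One Contractible Tile Is Undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether congruent copies of a single given tile tile the Euclidean plane. There are no matching rules and no preplaced tiles, and reflections may be allowed or forbidden. The tile is a contractible finite union of unit squares, that is, a tree of simple polygons joined at corners. It is used in only two orientations. Hence tiling $\mathbb Z^2$ by translates of two tiles is also undecidable, and here the number two is optimal. Our tile has pinch points, and the case of a single simple polygon remains open.

## 1. Introduction

A *tiling* is a covering of the plane by tiles with disjoint interiors. A *polyomino* is a nonempty finite union of closed unit grid squares, which we also regard as a finite subset of $\mathbb Z^2$. As in [4, 12], we do not require it to be edge-connected.

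### Previous results

Berger [1] proved that tiling the plane with a finite set of tiles is undecidable, and Golomb [5] transferred this to polyominoes. Whether one tile suffices is a long-standing question [6].

**With rotations.** Ollinger [13] proved undecidability for five tiles, Demaine and Langerman [3] for three simple polygons, and Stade [15] for two. Stade also proved it for one tile with additional matching rules. The MIT–ULB CompGeom Group [12] proved it for two polyominoes, one of them disconnected.

**With translations only.** One tile in $\mathbb Z^2$ is decidable, by Bhattacharya's theorem [2]. Undecidability was known for four edge-connected polyominoes [15] and for three general polyominoes [12].

**In other spaces.** Greenfeld and Tao proved undecidability for two tiles [7], and then for one tile [9], in periodic subsets of $\mathbb Z^2\times G_0$, where $G_0$ is a finite abelian group given in the input. Building on [9] and on OpenAI's aperiodic tile in $\mathbb Z^3$ [14], Demaine and Langerman [4] proved it for one polycube in each dimension $d\ge3$.

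Tables 1 and 2 of [4] classify the tiling problem for possibly disconnected polycubes by dimension and number of tiles. Exactly two entries are open: one tile in the plane with rotations, and two tiles in the plane by translations. We settle both.

### Results

Identify the plane with $\mathbb C$, so that $iF$ is the quarter turn of $F$.

**Theorem 1.** *There is an algorithm which, given a Turing machine $M$, outputs a contractible polyomino $F$ with the following properties.*

1. *Every tiling of the plane by congruent copies of $F$ is, after an isometry, a tiling by integer translates of $F$ and $iF$.*
2. *Such a tiling exists if and only if $M$ does not halt.*

**Corollary 2.** *The following problems are co-RE-complete, and hence undecidable, even for contractible polyominoes.*

* *(a) Given one polyomino, do its congruent copies tile the plane? Reflections may be allowed or forbidden, and the copies may or may not be required to follow the grid.*
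* *(b) Given two polyominoes, do their translates tile $\mathbb Z^2$? The same holds for $\mathbb R^2$.*

The tile $F$ is connected and simply connected, but its interior is disconnected: some of its squares are joined only at a corner. Different tiles cross each other at these pinch points, and the proof uses this essentially. We make no claim about tiles that are topological disks.

### Method

The tile is a union of three translates of a shape $P$ that is invariant under a quarter turn. Up to scale,
$$F=P+\{-g,0,g\},\qquad iF=P+\{-ig,0,ig\}.$$
A tiling by $F$ therefore consists of a tiling by translates of $P$, together with a partition of the set of translation vectors into straight trominoes.

All tilings by $P$ will be periodic. However, tiling a periodic set by trominoes is undecidable [12]. We design $P$ so that any set of translation vectors that can be partitioned into trominoes contains a prescribed hard instance.

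Section 3 describes that instance by conditions that mention no positions. Section 4 expresses these conditions by tiling equations in a finite quotient of $\mathbb Z[i]$. Section 5 turns the equations into one shape.

Programming with systems of tiling equations, and then merging the system into one equation, is due to Greenfeld and Tao [7, 8]. Our use of test tiles to exclude forbidden combinations of symbols is in the spirit of [14, 4]. The bumps and dents of the last step go back to Golomb [5]. The only tiling theorem used in the proof of Theorem 1 is Theorem 3 below.

## 2. Notation and the source problem

For subsets $T,E$ of an abelian group $\Gamma$, the notation $T\oplus E=\Gamma$ means that every element is uniquely $t+e$ with $t\in T$ and $e\in E$. We then say that $E$ *passes the test* $T$. Translating $T$ does not affect this property.

A *bar* in $\mathbb Z[i]$ is a translate of $\{-1,0,1\}$ or $\{-i,0,i\}$. A bar in a torus $\mathbb Z[i]/(N)$, $N\ge5$, is the image of a bar. For a nonzero $g\in\mathbb Z[i]$, a *$g$-bar* is a translate of $\{-g,0,g\}$ or $\{-ig,0,ig\}$.

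A subset of $\mathbb Z[i]$ is *tileable* if it is a disjoint union of bars. A subset of a torus is *tileable* if its preimage in $\mathbb Z[i]$ is tileable. **The tiling of the preimage need not be periodic.**

**Theorem 3** (MIT–ULB CompGeom Group [12]). *Given a doubly periodic family of disjoint bars in $\mathbb Z^2$, it is co-RE-complete to decide whether the family extends to a tiling of $\mathbb Z^2$ by bars.*

Fix such a family. Choose a positive multiple $N$ of $10$ such that $N$ and $iN$ are periods, and put
$$X=\mathbb Z[i]/(N),\qquad X_5=X/5X=\mathbb Z[i]/(5).$$
Let $Z\subseteq X$ be the set of cells not covered by the given bars. The question is whether $Z$ is tileable. We may assume $Z\ne\varnothing$, since otherwise we can replace the family by the empty family.

## 3. Describing the instance without positions

An *array* is a set $t+5X$, where $t$ is a bar of $X$. Let $\mathcal A$ consist of all bars, rows, columns and arrays of $X$, together with $Z$. We call its members *parts*. Let $\mathcal P$ be the set of all partitions of $X$ into parts.

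Every part except possibly $Z$ is tileable. We also use the following fact.

> $(*)$ Every part belongs to a partition in $\mathcal P$ whose other members are bars, rows and columns.

For $Z$, use the given bars. For a vertical bar or an array of vertical bars, divide the strips of three rows that it occupies into vertical bars, and use the remaining rows whole. The horizontal case is symmetric, and rows and columns are immediate.

A *model* is a family $(S_A)_{A\in\mathcal A}$ of possibly empty subsets of $X$ such that:

* **(M1)** For each $\Pi\in\mathcal P$, every point of $X$ lies in exactly one $S_A$ with $A\in\Pi$.
* **(M2)** Every $S_A$ is tileable.
* **(M3)** If $A$ is an array, then $S_A$ is the preimage of a subset of $X_5$ whose size is divisible by $3$.

If $Z$ is tileable, then $S_A=A$ is a model. The converse holds because every model is an isometric copy of this one.

**Lemma 4.** *If a model exists, then $Z$ is tileable.*

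*Proof.* **Step 1: there is a map $\theta:X\to X$ with $S_A=\theta^{-1}(A)$ for all parts $A$.**

Fix $x\in X$, and call $A$ *marked* if $x\in S_A$. Each partition in $\mathcal P$ has exactly one marked member. In particular, exactly one row and one column are marked. Let $p$ be their common cell.

Divide a strip of three consecutive rows into $N$ vertical bars, and complete the partition with rows. Exactly one of these bars is marked if the strip contains $p$, and none otherwise. So every marked vertical bar meets the row of $p$. Likewise, every marked horizontal bar meets the column of $p$.

Let $t$ be a marked vertical bar. It lies in three $3\times3$ squares. In the partition just used, replace the three vertical bars of one such square by three horizontal bars. One of the new bars must be marked, so the square meets the column of $p$. The only column meeting all three squares is that of $t$. Hence $p\in t$.

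It follows that a vertical bar is marked exactly when it contains $p$. The same holds for horizontal bars, and then for all parts by $(*)$. Put $\theta(x)=p$.

**Step 2: $\theta$ induces a bijection $\theta_5$ of $X_5$ that permutes the bars.**

Each point of $X_5$ is the intersection of two bars. By (M3), $\theta(x)\bmod5$ therefore depends only on $x\bmod5$. This defines $\theta_5$.

Put $n(v)=|\theta_5^{-1}(v)|$. By (M3), for $e\in\{1,i\}$,
$$n(v-e)+n(v)+n(v+e)\equiv0\pmod3 .$$
Thus $n(v+3e)\equiv n(v)\pmod3$. Since $3$ is invertible modulo $5$, the function $n$ is constant modulo $3$. Its values sum to $25$, so that constant is nonzero. Hence $\theta_5$ is surjective, and so bijective.

The inverse image of a bar of $X_5$ now has three elements. It is tileable by (M2), so it is a bar. As there are finitely many bars, $\theta_5$ permutes them.

**Step 3: $\theta$ is an isometry.**

Regard $\theta$ as a map $\mathbb Z[i]\to X$. Let $t$ be a bar in $\mathbb Z[i]$, and let $x\in t$. The bar $\theta_5(t)$ lifts to a bar $t'$ of $X$ containing $\theta(x)$. The set $\theta^{-1}(t')$ is tileable, contains $x$, and lies in $t+5\mathbb Z[i]$. The only bar in $t+5\mathbb Z[i]$ containing $x$ is $t$. Therefore $\theta(t)\subseteq t'$, and equality holds because $\theta_5$ is injective. So $\theta$ maps bars onto bars.

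Two adjacent cells are the intersection of two bars, and $\theta$ is injective on the union of those bars. Their images are two bars sharing exactly two cells, which must be adjacent. Thus $\theta$ preserves adjacency, and it sends the middle of a bar to the middle of its image.

Put $u(z)=\theta(z+1)-\theta(z)$ and $v(z)=\theta(z+i)-\theta(z)$. These are unit vectors with $u(z+1)=u(z)$ and $v(z+i)=v(z)$. They are perpendicular, because the two bars centred at $z$ have different images. Finally,
$$u(z+i)-u(z)=v(z+1)-v(z).$$
The left side is $0$ or $-2u(z)$, and the right side is $0$ or $-2v(z)$. So both vanish, and $u$ and $v$ are constant. Thus $\theta$ is induced by an isometry of $\mathbb Z^2$. Since $\theta^{-1}(Z)=S_Z$ is tileable, so is $Z$. ∎

## 4. Expressing models by tiling equations

**Proposition 5.** *From the instance one can compute an even integer $L>0$, an element $\bar g\equiv1\pmod2$ of $\Gamma=\mathbb Z[i]/(L)$, and a nonempty family of nonempty tests $T\subseteq\Gamma$ with the following properties. Call $E\subseteq\Gamma$ a solution if it passes all the tests.*

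* *(a) If $E$ is a solution, then so is $iE$.*
* *(b) Let $g\in\mathbb Z[i]$ be any lift of $\bar g$. Then $Z$ is tileable if and only if the preimage in $\mathbb Z[i]$ of some solution is a disjoint union of $g$-bars.*

A solution will describe many labellings of $X$, indexed by *modes* $k$. A partition into $g$-bars will force the level sets of each labelling to be tileable. Intersections of parts are usually not tileable, so no single mode can display a whole model. Instead, each mode displays one partition or one part, and invariance conditions pass information between the modes.

### 4.1 Labels

Let $I=\mathcal A\sqcup\mathcal P$. A *label* is a tuple
$$(\mu_1,\mu_2,\mu_3,\alpha,\beta,\gamma,\delta)\in I^3\times\mathcal A\times\{0,1\}^3$$
satisfying the following rules. Here $\mu=(\mu_1,\mu_2,\mu_3)$, and $\Pi$ ranges over $\mathcal P$.

* **(R1)** If $\mu_1=\mu_2=\Pi$, then $\alpha\in\Pi$.
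* **(R2)** If $\mu=(\Pi,\Pi,A)$ with $A\in\Pi$, then $\beta=1$ exactly when $\alpha=A$.
* **(R3)** If $\mu=(\Pi,A,A)$ with $A\in\Pi$, then $\beta=\gamma$.
* **(R4)** If $\mu=(A,A,A)$ with $A$ an array, then $\delta=\gamma$.

We encode labels by bits. For each $l\in\{1,2,3\}$, encode $\mu_l$ by a set $J_l$ of $|I|$ bits, exactly one of which is $1$. Encode $\alpha$ in the same way. Use one bit for each of $\beta,\gamma,\delta$. Finally, add a second copy of $\delta$, called *bit $0$*. Let $J$ be the set of all bits, and let $R\subseteq\{0,1\}^J$ be the set of codes of labels.

### 4.2 The group

Choose distinct primes $r_j>N^2$ for $j\in J$, all congruent to $1$ modulo $4$. For $j\in J_l$, put $\rho_j=\prod_{j'\in J_l\setminus\{j\}}r_{j'}$. The numbers $\rho_j$, $j\in J_l$, have greatest common divisor $1$, so every large integer is a combination of them with positive integer coefficients. We can therefore choose three further distinct primes $q_1,q_2,q_3>N$, congruent to $1$ modulo $4$, with
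$$q_l=\sum_{j\in J_l}n_j\rho_j,\qquad n_j\in\mathbb Z_{\ge1}. \tag{1}$$

Let $L=Nq_1q_2q_3\prod_jr_j$. Primes congruent to $1$ modulo $4$ split in $\mathbb Z[i]$, so the Chinese remainder theorem gives a ring isomorphism
$$\Gamma=X\times K\times C\times B,\qquad K=\prod_{l=1}^3K_l,\quad C=\prod_{l=1}^3C_l,\quad B=\prod_{j\in J}B_j,$$
where $K_l=C_l=\mathbb F_{q_l}$ and $B_j=\mathbb F_{r_j}^2$. We write elements as $(x,k,c,b)$, with $b_j=(b_j^0,b_j^1)$. Multiplication by $i$ acts on each factor separately. On $B_j$, it multiplies the two coordinates by the two square roots of $-1$.

Let $\bar g$ have $x=1$, $b_0^1=1$, and all other coordinates zero. Since $N$ is even, $\bar g\equiv1\pmod2$.

Put $D=X\times K$. To each bit $j$ assign a subgroup $\Lambda_j\le D$ as follows.

| bit $j$ encodes | $\Lambda_j$ |
|---|---|
| $\mu_l$ | $X\times\prod_{l'\ne l}K_{l'}$ |
| $\alpha$ | $K_3$ |
| $\beta$ | $K_2$ |
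| $\gamma$ | $K_1$ |
| $\delta$ (both copies) | $5X$ |

Each $\Lambda_j$ is invariant under multiplication by $i$.

### 4.3 The tests

A *line of type* $\varepsilon\in\{0,1\}$ in $B_j$ is a set $\{b_j^\varepsilon=\text{constant}\}$. A *box* is a product $\prod_j\ell_j\subseteq B$ of such lines. Its *type* is the vector of their types.

Call $E\subseteq\Gamma$ *admissible* if:

* **(A1)** For each $d\in D$, the set $E\cap(\{d\}\times C\times B)$ projects bijectively onto a box $\prod_j\ell_j(d)$ whose type lies in $R$.
* **(A2)** We have $\ell_j(d+\lambda)=\ell_j(d)$ for all $j\in J$, $d\in D$ and $\lambda\in\Lambda_j$.

An admissible set assigns a label to each $d\in D$. If $E$ is admissible, then so is $iE$.

**Lemma 6.** *One can compute tests such that $E$ passes them all if and only if $E$ is admissible.*

*Proof.* Use the test $\{0\}\times C\times Q$ for every $Q\subseteq B$ that is passed by all boxes with type in $R$. Passing these tests means that each fibre of $E$ projects injectively to a set $E_d\subseteq B$ that passes every such $Q$. So (A1) implies that the tests are passed. We prove the converse.

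*The set $E_d$ is a box.* Every box passes
$$\Delta=\{b: b_j^0=b_j^1\text{ for all }j\}.$$
Hence $|E_d|=\prod_jr_j$, and $E_d$ has at most $r_j$ points in each coset of $B_j$.

Let $e^0,e^1$ be the basis vectors of $B_j$. The indicator $f$ of a box is invariant under $e^0$ or under $e^1$, so
$$f(b)+f(b-e^0-e^1)=f(b-e^0)+f(b-e^1). \tag{2}$$
Thus every box also passes the set obtained from $\Delta$ by replacing $0$ and $e^0+e^1$ with $e^0$ and $e^1$. Subtracting the two tiling equations for $E_d$ shows that its indicator satisfies (2).

On each coset of $B_j$, that indicator therefore has the form $f_0(b_j^0)+f_1(b_j^1)$, with $f_0,f_1$ integer-valued. If both summands were nonconstant, the sum would take at least three values. So the intersection of $E_d$ with the coset is a union of parallel lines. By the size bound, it is empty or a single line.

Start with one such line in direction $j$. For each other $j'$ in turn, replace every point obtained so far by the line of $E_d$ through it in direction $j'$. This produces $\prod_{j'}r_{j'}$ distinct points, and hence all of $E_d$. So the projection of $E_d$ to $B_j$ is a line. This holds for every $j$, and by cardinality $E_d$ is the product of these lines.

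*Its type lies in $R$.* Let $\tau\notin R$. Order $J$ cyclically, and write $p_j=b_j^{1-\tau_j}$. Define $Q_\tau$ by letting the $p_j$ be arbitrary and setting
$$b_j^{\tau_j}=p_j-\mathbf 1[p_{j-1}=1]\qquad(j\in J).$$
A box of type $\sigma$ passes $Q_\tau$ exactly when the map $b\mapsto(b_j^{\sigma_j})_j$ is injective on $Q_\tau$.

If $\sigma\ne\tau$, this map reveals some $p_j$ directly. Going round the cycle, we recover each next $p_j$, either directly or from $b_j^{\tau_j}$ and $p_{j-1}$. So the map is injective. If $\sigma=\tau$, the choices $p=(0,\dots,0)$ and $p=(1,\dots,1)$ have the same image. Thus $Q_\tau$ is one of our sets $Q$, and it excludes the type $\tau$. This proves (A1).

*Enforcing (A2).* Let $T=\{0\}\times C\times\Delta$, and let $T_j$ be its subset defined by $b_j=0$. Given (A1), the sum $T_j+E$ covers each point of $\{(d,c,b):b_j\in\ell_j(d)\}$ exactly once, and covers nothing else. Hence $E$ passes $(T\setminus T_j)\cup(T_j+\lambda)$ if and only if $\ell_j$ is invariant under $\lambda$. Add these tests for all $j$ and all $\lambda\in\Lambda_j$. ∎

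We add six more tests. For $l\in\{1,2,3\}$ and either sign, take the kernel of the surjective homomorphism
$$\Phi_l^\pm(x,k,c,b)=\Big(x,\ (k_{l'})_{l'\ne l},\ c_l,\ (b_j^0)_{j\in J_l},\ (b_j^0\pm b_j^1)_{j\notin J_l}\Big).$$
A set $E$ passes this test if and only if $\Phi_l^\pm$ maps $E$ bijectively onto its target. Multiplication by $i$ exchanges the kernels of $\Phi_l^+$ and $\Phi_l^-$. This completes the list of tests and proves Proposition 5(a).

The last six tests force all modes to occur.

**Lemma 7.** *In a solution, $\mu_l$ depends only on $k_l$ and takes every value in $I$.*

*Proof.* The first claim follows from (A2). Suppose that, for some $j\in J_l$, the line $\ell_j(d)$ has type $0$ for every $d$. Count the points of $E$ with $b_j^0=0$.

Each box contributes either $0$ or $\prod_{j'}r_{j'}$ points, so the count is divisible by $r_j$. But $\Phi_l^+$ is bijective on $E$, so the count equals
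$$|E|/r_j=|D|\prod_{j'\ne j}r_{j'},$$
which is not divisible by $r_j$. ∎

### 4.4 Slices

Let $\chi:\mathbb Z[i]\to\mathbb F_{r_0}$ be the ring homomorphism given by the coordinate $b_0^1$. For $y\in\mathbb Z[i]$, the element $\bar gy$ has $x=y\bmod N$ and $b_0^1=\chi(y)$, and its other coordinates vanish. For $w\in K\times C\times B$, define the *slice*
$$E^w=\{y\in\mathbb Z[i]:(0,w)+\bar gy\in E\}.$$

Let $g$ lift $\bar g$. Since $g\equiv1\pmod N$, every coset of $g\mathbb Z[i]$ contains an element $z\equiv0\pmod N$. The map $y\mapsto z+gy$ identifies $\mathbb Z[i]$ with this coset, and bars with $g$-bars. Each $g$-bar lies in a single coset. Therefore:

> The preimage of $E$ in $\mathbb Z[i]$ is a disjoint union of $g$-bars if and only if all slices of $E$ are tileable.

Let $E$ be admissible, and fix $k\in K$. Regard the labels and lines at $(y\bmod N,k)$ as functions of $y\in\mathbb Z[i]$. Write
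$$\ell_0(y,k)=\{b_0^{\delta(y)}=\varphi(y)\},\qquad \psi(y)=\varphi(y)-\delta(y)\chi(y).$$
By (A2), $\delta$ and $\varphi$ are invariant under $5\mathbb Z[i]$. For fixed $b$, the slices $E^{(k,c,b)}$ with $c\in C$ are pairwise disjoint by (A1), and
$$\bigsqcup_{c\in C}E^{(k,c,b)}=\big\{y:\ b_j\in\ell_j(y,k)\text{ for all }j\ne0,\ \text{ and }\ b_0^{\delta(y)}=\psi(y)\big\}. \tag{3}$$

### 4.5 A solution with tileable slices gives a model

Let $E$ be a solution all of whose slices are tileable.

**Lemma 8.** *Fix $k\in K$.*

* *(a) There is a tiling of $\mathbb Z[i]$ by bars such that the label and $\psi$ are constant on each bar.*
* *(b) The image of $\{y:\delta(y)=1\}$ in $X_5$ has size divisible by $3$.*

*Proof.* (a) Divide $\mathbb Z[i]$ into classes according to the tuple of lines $(\ell_j(y,k))_{j\ne0}$. The label is constant on each class, because bit $0$ is a duplicate.

Fix a class $V$. For each $j\ne0$, at most $N^2<r_j$ lines $\ell_j(y,k)$ occur, and two distinct lines share at most one point. So we can choose $b_j$ on the line belonging to $V$ and on none of the others. With $b_0=(t,t)$, the set (3) is $\{y\in V:\psi(y)=t\}$. Hence these sets are tileable. As $V$ and $t$ vary, they partition $\mathbb Z[i]$.

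(b) Form a graph on $\{y:\delta(y)=1\}$ by joining adjacent cells with the same value of $\psi$. On this set, $\psi(y+5\lambda)=\psi(y)-5\chi(\lambda)$. So the graph is invariant under $5\mathbb Z[i]$.

No component contains two distinct cells that are congruent modulo $5$. Otherwise, take a shortest path in the graph joining such a pair. Its cells other than the last are pairwise incongruent, so it has at most $25$ steps. Its ends therefore differ by $5\lambda$ with $0<|\lambda|^2\le25$. They have the same value of $\psi$, so $\chi(\lambda)=0$. Then $r_0$ divides $\lambda\bar\lambda$, which contradicts $r_0>100$.

Thus every component is finite and injects into $X_5$. By (a), it is a disjoint union of bars, so its size is divisible by $3$. Two components whose images meet are translates of each other under $5\mathbb Z[i]$, and so have the same image. The claim follows. ∎

By Lemma 7, for each $l$ and each $\iota\in I$ we can fix an element of $K_l$ at which $\mu_l=\iota$. Write $[\iota_1,\iota_2,\iota_3]$ for the resulting element of $K$. Define
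$$S_A=\{x\in X:\gamma(x,[A,A,A])=1\}.$$
Lemma 8(a) gives (M2). Rule (R4) and Lemma 8(b) give (M3). For $A\in\Pi\in\mathcal P$, we have
$$
\begin{aligned}
\gamma(x,[A,A,A])&=\gamma(x,[\Pi,A,A])&&\text{by (A2)}\\
&=\beta(x,[\Pi,A,A])&&\text{by (R3)}\\
&=\beta(x,[\Pi,\Pi,A])&&\text{by (A2)}\\
&=\mathbf 1\big[\alpha(x,[\Pi,\Pi,A])=A\big]&&\text{by (R2)}\\
&=\mathbf 1\big[\alpha(x,[\Pi,\Pi,\Pi])=A\big]&&\text{by (A2)}.
\end{aligned}
$$
By (R1), the last expression equals $1$ for exactly one $A\in\Pi$. This is (M1). By Lemma 4, $Z$ is tileable.

### 4.6 Constructing a solution with tileable slices

Assume that $Z$ is tileable. Then every part is tileable, and by $(*)$ so is the complement of every part.

**The bits in $J_l$.** Consider all pairs consisting of an index $j\in J_l$ and a tuple of offsets $(o_{j'})_{j'\in J_l\setminus\{j\}}$, where $o_{j'}\in\mathbb F_{r_{j'}}$. Allocate $n_j$ elements of $K_l$ to each such pair. By (1), this can be done using each element exactly once. For an element $k_l$ allocated to this pair, put
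$$\ell_j=\{b_j^1=0\},\qquad \ell_{j'}=\{b_{j'}^0=o_{j'}\}\quad(j'\in J_l\setminus\{j\}).$$
This also defines $\mu_l$ as a function of $k_l$.

Now consider the tuples $(k_l,(b_j)_{j\in J_l})$ in which each $b_j$ lies on its line. For any prescribed value of $(b_j^0)_{j\in J_l}$, there are exactly $\sum_jn_j\rho_j=q_l$ such tuples. Indeed, for each $j$ there are $n_j$ choices of $k_l$ with the correct offsets, and then $\rho_j$ choices of the free coordinates $b_{j'}^1$. Number these $q_l$ tuples by the elements of $C_l$. This defines a function $c_l(k_l,(b_j)_{j\in J_l})$.

**The other bits.** At $(x,k)$, define the rest of the label as follows.

* If $\mu_1=\mu_2=\Pi\in\mathcal P$, then $\alpha$ is the member of $\Pi$ containing $x$. Otherwise $\alpha$ is a fixed default part.
* If $(\mu_1,\mu_3)=(\Pi,A)$ with $A\in\Pi\in\mathcal P$, then $\beta=\mathbf 1[x\in A]$. Otherwise $\beta=0$.
* If $\mu_2=\mu_3=A\in\mathcal A$, then $\gamma=\mathbf 1[x\in A]$. Otherwise $\gamma=0$.
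* If $\mu=(A,A,A)$ with $A$ an array, then $\delta=\mathbf 1[x\in A]$. Otherwise $\delta=0$.

Rules (R1)–(R4) hold. For each of these bits, take the line of the required type through the origin, except for bit $0$ when $\delta=1$. For that case, fix for every array $A$ a bar $t_A\subset\mathbb Z[i]$ with $A=t_A+5X$. In a mode with $\mu=(A,A,A)$, put
$$\varphi(y+5\lambda)=\chi(y)\qquad(y\in t_A,\ \lambda\in\mathbb Z[i]).$$
Then $\psi$ is constant on each bar $t_A+5\lambda$.

Let $E$ consist of all $(x,k,c,b)$ such that $b$ lies in the box defined at $(x,k)$ and each $c_l$ has the value defined above. This set is admissible.

From the value of $\Phi_l^\pm$ at a point of $E$, we recover the point as follows. The numbering gives $k_l$ and $(b_j)_{j\in J_l}$. Now $(x,k)$ is known, and hence so are all the lines. Each remaining $b_j$ is determined by its line and by $b_j^0\pm b_j^1$. Finally, $k$ and $b$ determine $c$. Thus $\Phi_l^\pm$ is injective on $E$, and it is bijective by cardinality. So $E$ is a solution.

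**Its slices are tileable.** Fix $k$. If $\mu_1=\mu_2=\Pi\in\mathcal P$, the level sets of the label are the members of $\Pi$. Otherwise, either the label is constant, or its level sets are the part $\mu_3$ and its complement. In all cases the level sets are tileable.

Tile them, using the bars $t_A+5\lambda$ where $\delta=1$. On each bar, $\delta$, $\psi$ and all lines $\ell_j$ with $j\ne0$ are constant. So every set (3) is a union of these bars. Since $k$ and $b$ determine $c$, every nonempty slice is one of the sets (3). This completes the proof of Proposition 5. ∎

## 5. Building the tile

We first construct a tree in the square grid, and then thicken it to a polyomino.

### 5.1 Lifting the tests

A *lift* of a test $T\subseteq\Gamma$ is a subset of $\mathbb Z[i]$ that maps bijectively onto $T$. Make a list $U_1,\dots,U_m$, with $m$ even, as follows.

* $U_1,\dots,U_4$ are lifts of some test.
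* $U_5$ and $U_6$ are obtained from $U_4$ by moving one element by $L$ and by $iL$, respectively.
* The remaining sets are lifts of tests, and every test occurs at least once.

If $E\subseteq\mathbb Z[i]$ passes $U_4$, $U_5$ and $U_6$, then subtracting the tiling equations gives $E+L=E+iL=E$. Together with Proposition 5(a), this shows that
$$i^kU_j\oplus E=\mathbb Z[i]\ \text{ for all }j,k\quad\Longleftrightarrow\quad E\text{ is the preimage of a solution}. \tag{4}$$

Statement (4) remains true if we translate each $U_j$ separately. It also remains true if we move individual elements of $U_1,U_2,U_3$ by elements of $L\mathbb Z[i]$. We will use both freedoms.

### 5.2 One shape for all the tests

An *edge* is a unit segment between adjacent points of $\mathbb Z[i]$. For a large integer $a$, put
$$s=2(a+i),\qquad h=a^2+1,\qquad G=\{z\mapsto i^kz+s\lambda:\ k\in\mathbb Z,\ \lambda\in\mathbb Z[i]\}.$$

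There are $|s|^2=4h$ classes of horizontal edges modulo $s\mathbb Z[i]$. The edges of the two segments $[-h,h]$ and $s/2+[-h,h]$ represent each class exactly once. To see this, note that $s\mathbb Z[i]\cap\mathbb R=2h\mathbb Z$, that every element of $s\mathbb Z[i]$ has even imaginary part, and that $\operatorname{Im}(s/2)=1$. Put
$$W=[0,h]\ \cup\ (s/2+[-h,0]).$$
Then $W,iW,-W,-iW$ together represent each class of edges exactly once. Thus $G$ acts freely on edges, with fundamental domain $W$.

Let $n=2h/m$. Cut each of the two segments of $W$ into $m/2$ *sticks* of length $\lfloor n\rfloor$ or $\lceil n\rceil$. Name the sticks $W_1,\dots,W_m$ so that $W_1$ has left end $0$ and $W_2$ has right end $s/2$. Define the edge set
$$P=\bigcup_{k=0}^3\ \bigcup_{j=1}^m i^k(W_j+sU_j).$$
Clearly $iP=P$.

Consider an edge $e+sz$ with $e$ in $i^kW_j$. The number of translates $P+sv$, $v\in E$, containing it is the number of representations of $z$ in $i^kU_j+E$. So (4) gives
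$$\text{the sets }P+sv\ (v\in E)\text{ partition the edges}\iff E\text{ is the preimage of a solution}. \tag{5}$$

For a lift $g$ of $\bar g$, put
$$Y=(P-sg)\cup P\cup(P+sg).$$

**Lemma 9.** *One can compute $a$, $g$ and permitted modifications of the sets $U_j$ such that:*

* *the three translates forming $Y$ are edge-disjoint;*
* *$Y$ is a tree;*
* *$Y$ does not contain two opposite sides of any unit square.*

*Proof.* Let $a\to\infty$, keeping $L$, $m$ and the original sets $U_j$ fixed. Then $n$ has order $a^2$, while every point of the plane is within $O(a)$ of $sL\mathbb Z[i]$. So a stick can be moved to any prescribed position with error $O(a)=o(n)$, even by a vector in $sL\mathbb Z[i]$. All positions below are meant up to this error, unless called exact.

Choose $g$ with $sg/2$ at $(1.7+0.4i)n$. Translate $U_1,U_2,U_3$ so that one distinguished element of each gives the following stick.

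* **The root.** The element $0\in U_1$ gives a horizontal stick from exactly $0$ to $n$.
* **The tip stick.** The element $(g-1)/2\in U_2$ gives a horizontal stick from $(0.7+0.4i)n$ to exactly $sg/2$. Here we use $g\equiv1\pmod2$.
* **The spine.** An element $u\in U_3$ is placed so that the vertical stick $i(W_3+su)$ runs from $(0.8-0.5i)n$ to $(0.8+0.5i)n$.

Call all other sticks $W_j+su$, $u\in U_j$, *bristles*. Fix distinct rationals $y_1,\dots,y_m\in(0.1,0.3)$. Move all bristles with index $j$ together, so that they run from $(0.6+iy_j)n$ to $(1.6+iy_j)n$. For $j>3$, this is done by translating $U_j$. For $j\le3$, it is done by adding a common element of $L\mathbb Z[i]$ to the undistinguished elements.

```
                  |
                --+------------------*  sg/2   (tip stick)
              ----+----------------
              ----+----------------            (bristles)
0 *---------------+----                        (root)
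                  |
                  |  (spine)
```

Two bristles with the same index differ in height by
$$\operatorname{Im}\big(s(u-u')\big)=2\operatorname{Re}(u-u')+2a\operatorname{Im}(u-u').$$
The differences $u-u'$ range over a fixed finite set of nonzero values. For large $a$, the height difference is therefore a nonzero even integer.

So the horizontal sticks lie at heights that differ by at least $2$, and each crosses the spine once. Together with the spine they form a tree $H$, and $P=\bigcup_k i^kH$.

The tree $H$ lies in $\{0\}\cup\{z:|\operatorname{Im}z|<\operatorname{Re}z\}$. Apart from the root, it stays at distance of order $n$ from the boundary of this sector. Thus its four rotations meet only at $0$. So $P$ is a tree, and it contains no two opposite sides of a unit square.

Finally, $P$ lies in the strip $|\operatorname{Re}z|\le\operatorname{Re}(sg/2)$, and only the tip stick comes within distance $2$ of the right boundary. The translate $P+sg=sg-P$ is the image of $P$ under the half turn about $sg/2$. It meets $P$ only at that point, where the two tip sticks continue each other in a straight line. The same holds on the left.

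Hence the three properties hold for all large $a$. They can be checked, so a search finds a suitable $a$. ∎

Both $Y$ and $iY$ consist of three translates $P+sv$, with $v$ running over a $g$-bar, and $-Y=Y$. Consequently, (5) and Proposition 5(b) give
$$\text{the edges can be partitioned into sets }f(Y),\ f\in G\quad\Longleftrightarrow\quad Z\text{ is tileable}. \tag{6}$$

### 5.3 Thickening the tree

Replace each edge by the closed square having that edge as a diagonal. We call these squares *diamonds*. They form a square grid turned through $45^\circ$, on which $G$ acts freely. Let $F_0$ be the union of the diamonds of $Y$.

In each unit square of the original grid, the diamonds of $Y$ contribute no triangle, one triangle, or two adjacent triangles, by Lemma 9. These triangles have their apex at the centre of the square. Their union deformation retracts onto the union of their bases. Thus $F_0$ deformation retracts onto the tree $Y$, and is contractible.

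It remains to force all copies of the tile to be placed by elements of $G$.

A *flag* is a diamond together with one of its sides. Number the $G$-orbits of flags $0,\dots,\nu-1$. Rotate and scale the picture, conjugating $G$ accordingly, so that the diamonds become the squares of the grid $50\nu\mathbb Z[i]$. The elements of $G$ still have the form $z\mapsto i^kz+v$ with $v\in\mathbb Z[i]$.

For a flag in orbit $e$, use orientation-preserving coordinates in which its diamond is $[0,50\nu]^2$ and its side is the bottom. Put $w_e=2(\nu+e)$. Remove the rectangle
$$[20\nu-w_e/2,\ 20\nu+w_e/2]\times[0,1]$$
from the diamond, and give it to the neighbour below. This creates a *slot* in the diamond and a *tooth* on the neighbour.

Do this for every flag. Each diamond $c$ becomes a simple polygon $J_c$ with integer vertices and axis-parallel sides, called a *piece*. In the coordinates above, the bottom of $J_c$ has a slot centred at $20\nu$ and a tooth centred at $30\nu$. The pieces tile the plane, and $f(J_c)=J_{f(c)}$ for $f\in G$. Define
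$$F=\bigcup_{c\subseteq F_0}J_c .$$
We have only bent the sides of the diamonds, within disjoint neighbourhoods away from their corners. So $F$ is homeomorphic to $F_0$, and it is a contractible polyomino.

**Lemma 10.** *Suppose that the plane is tiled by sets $f(J_c)$, where the maps $f$ are arbitrary isometries, and that one of these maps is the identity. Then all the maps lie in $G$, and every piece occurs exactly once.*

*Proof.* The tiling is locally finite, since the pieces have bounded diameter and area bounded below.

All corners of pieces have angle $90^\circ$ or $270^\circ$. Call a side of a piece *convex* if both its ends are $90^\circ$ corners. A convex side is either the tip of a tooth, of length $w_e\in[2\nu,4\nu)$, or it has length at least $18\nu$.

Suppose that $J_c$ occurs in the tiling, and consider one of its slots, of width $w_e$. Let $\sigma$ be the inner side of the slot, of length $w_e$. Both ends of $\sigma$ are $270^\circ$ corners of $J_c$.

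The segment $\sigma$ is covered by sides of other pieces. None of these sides extends beyond $\sigma$, since it would enter the interior of $J_c$. Each of them is convex, since $J_c$ occupies an angle of at least $180^\circ$ at every point of $\sigma$. As $w_e<4\nu$, there is only one such side. It is therefore the tip of a tooth of width $w_e$, on some member $f(J_{c''})$ of the tiling.

Let $c'$ be the neighbour of $c$ across this slot. The width determines the orbit of the flag. So some $f_0\in G$ maps $J_{c''}$ to $J_{c'}$ and carries that tooth into the slot. The maps $f$ and $f_0$ both send the tip onto $\sigma$, with the piece on the same side. Hence either $f=f_0$, or $f$ is $f_0$ followed by reflection in the perpendicular bisector of $\sigma$.

In the second case, use the coordinates of the flag. The reflected diamond spans the interval $[-10\nu,40\nu]$, and its slot is centred at $10\nu$. The reflected piece then overlaps the tooth of $J_c$ at $30\nu$, which is impossible. So $f=f_0$.

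Thus, whenever a piece occurs, its four neighbours occur and are placed by elements of $G$. By induction this holds for every piece. These pieces fill the plane, so the tiling has no other members. ∎

### Proof of Theorem 1

By Theorem 3, we can compute from $M$ an instance for which $Z$ is tileable if and only if $M$ does not halt. Construct $F$ as above.

Take any tiling by congruent copies $f(F)$, and apply an isometry so that one of the maps $f$ is the identity. Cut every copy into its pieces. By Lemma 10, all the maps lie in $G$, and the sets $f(Y)$ partition the edges. Since $-F=F$, each tile is an integer translate of $F$ or $iF$. This proves part 1. It also shows, by (6), that $Z$ is tileable.

Conversely, if $Z$ is tileable, then (6) gives a partition of the edges into sets $f(Y)$ with $f\in G$. The corresponding sets $f(F)$ tile the plane. This proves part 2. ∎

## 6. Consequences

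**Proof of Corollary 2.** Theorem 1 gives co-RE-hardness of every variant, using $F$ for (a) and the pair $F,iF$ for (b).

Membership in co-RE is standard; compare [3]. By area, there is a computable bound on the number of non-overlapping tiles that can meet a disk of integer radius $r$. Whether some packing covers that disk is therefore decidable. On the grid this is a finite search. Otherwise it is a first-order statement about the reals, and Tarski's theorem applies.

If every disk can be covered, a diagonal subsequence of the placements converges to a tiling, as in the Extension Theorem [10]. So the absence of a tiling is witnessed by some $r$. ∎

For the next statement, a *corona* of a finite packing is a set of further tiles, each touching the packing, that extends it to a packing whose union contains the old union in its interior. Holes in the unions are allowed. The *Heesch number* of a tile is the supremum of the numbers of successive coronas around one copy. See [11] for the classical problem, which concerns disks.

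**Corollary 11.**

* *(a) There is a contractible polyomino $F$ such that translates of $F$ and $iF$ tile $\mathbb Z^2$, but no tiling by congruent copies of $F$ has a nonzero period. In particular, the smallest aperiodic set of translational tiles in $\mathbb Z^2$ has exactly two members.*
* *(b) The finite Heesch numbers of contractible polyominoes are not bounded by any computable function of the tile.*
* *(c) In the wallpaper group $p4=\mathbb Z^2\rtimes\mathbb Z/4$, it is undecidable whether left translates of a given finite set tile the group. So decidability of this problem does not pass from $\mathbb Z^2$ to groups containing it with finite index.*

*Proof.* (a) The grid tilings by $F$ and $iF$ form a two-dimensional subshift of finite type. If one of them has a nonzero period, the usual pigeonhole argument gives one with two independent periods, and such a tiling can be found by search. If this happened for every tile of Theorem 1 that tiles the plane, non-halting would be recursively enumerable. One translational tile cannot be aperiodic in $\mathbb Z^2$, by [2].

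(b) Only boundedly many non-overlapping tiles can meet a given disk about the first tile. Each corona adds such a tile until the disk is covered. So a tile that does not tile the plane has finite Heesch number.

On the other hand, a packing that covers a disk of radius $(k+2)\operatorname{diam}F$ contains $k$ successive coronas. Given a computable bound, we could take $k$ above that bound and decide tileability by testing one disk.

(c) Let $p4$ act on $\mathbb Z[i]$ by the maps $z\mapsto i^kz+v$. For a finite $F\subset\mathbb Z[i]$, put $\widehat F=\{f\in p4:f(0)\in F\}$. Then $f\widehat F=\widehat{f(F)}$. So left translates of $\widehat F$ tile $p4$ exactly when rotated translates of $F$ tile $\mathbb Z^2$. Apply Corollary 2(a). ∎
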